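\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.02in]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathcal F}
\newcommand{\MM}{\mathcal M}
\newcommand{\GG}{\mathcal G}
\newcommand{\VV}{\mathcal V}
\newcommand{\oo}{\mathfrak o}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ent}{Ent}
\newcommand{\step}[1]{\par\medskip\noindent\emph{#1}}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.4em}

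\title[Entire curves in manifolds of general type]{The Hausdorff Dimension of the Union of Entire Curves in a Projective Manifold of General Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $X$ be a complex projective manifold of general type and dimension $n$. We show that the union of all entire curves in $X$ has Hausdorff dimension at most $2n-2$. This is the bound predicted by the Green--Griffiths--Lang conjecture. In particular, almost every point of $X$ lies on no entire curve. We also show that every Zariski dense entire curve in $X$ lifts to a curve tangent to an algebraic foliation, whose conormal sheaf contains a subbundle of the pulled-back cotangent bundle of $X$ of positive degree along the curve.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
This paper concerns the size of the set covered by entire curves in a projective manifold of general type. Green--Griffiths and Lang conjectured that this set lies in a proper algebraic subvariety \cite{GG80,Lang86}. We prove that it satisfies the dimension bound which their conjecture implies, in every dimension and with no further hypothesis. We do not prove that it lies in a subvariety, so the conjecture itself remains open.

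The question is the counterpart of recent flexibility theorems. Du--Guo--Xie proved that rationally connected projective manifolds are Oka-1 \cite{DGX26}, and these manifolds are now known to be Oka \cite[Theorem~1.13]{ADGWX26}. Alarc\'on--Forstneri\v c, who introduced Oka-1 manifolds, discuss their conjectural relation to Campana's special manifolds \cite[\S1]{AF25}. The most basic consequence of the Oka-1 property is that every point lies on an entire curve. Our theorem shows that this consequence alone excludes general type. As far as we know, this was open even for surfaces.

\subsection{Conventions}
Projective manifolds are complex, connected, and of positive dimension. An \emph{entire curve} is a nonconstant holomorphic map from $\C$. We write $\Ent(X)$ for the union of the images of all entire curves in $X$. Hausdorff dimension $\dim_H$ refers to any Riemannian metric.

Foliations are algebraic and may be singular. A curve is \emph{tangent} to a foliation if it is not contained in the singular locus and is tangent to the leaves outside that locus. We put $\Delta_r=\{|z|<r\}\subset\C$. The Nevanlinna characteristic of a curve $F$ with respect to a line bundle $L$ is denoted by $T_{\Delta_r}(F,L)$.

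\subsection{The dimension theorem}
\begin{theorem}\label{thm:main}
If $X$ is a projective manifold of general type and dimension $n$, then
\[
\dim_H\Ent(X)\leq 2n-2 .
\]
In particular, $\Ent(X)$ has Lebesgue measure zero.
\end{theorem}

For $n\geq2$, equality holds after blowing up a point of $X$. Any two points of a connected Oka-1 manifold lie on an entire curve, so we obtain the following statement.

\begin{corollary}
Let $X$ be of general type. There is a subset of $X$ of Hausdorff dimension at most $2\dim X-2$ which contains the image of every nonconstant holomorphic map from every connected Oka-1 manifold.
\end{corollary}

\subsection{The foliation theorem}
The algebraic half of the proof gives a result about individual curves.

\begin{theorem}\label{thm:foliation}
Let $X$ be of general type, let $H$ be ample, and let $f:\C\to X$ be Zariski dense. There are a projective manifold $Z$, a surjective morphism $\pi:Z\to X$, a foliation $\FF$ on $Z$, and a nonzero subbundle $E\subset\pi^*\Omega^1_X$ with the following properties.
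\begin{enumerate}
\item The bundle $E$ annihilates $d\pi(T\FF)$.
\item The curve $f$ has a lifting $F:\C\to Z$ tangent to $\FF$.
\item $\limsup_{r\to\infty}T_{\Delta_r}(F,\det E)/T_{\Delta_r}(f,H)>0$.
\end{enumerate}
\end{theorem}

By (i), the leaves of $\FF$ project with positive codimension in $X$.

\subsection{Relation to previous work and proof strategy}
A manifold of general type is not dominated by a holomorphic family of entire curves \cite{KO75}. Entire curves have no finite-dimensional parameter spaces, so this does not bound $\Ent(X)$. Algebraic degeneracy is known under additional hypotheses. Examples are McQuillan's theorem for surfaces with $c_1^2>c_2$ \cite{McQ98} and the theorems on general hypersurfaces of large degree \cite{DMR10,Bro17}. The recent preprints \cite{OAI26,Zha26} go in the converse direction, from hyperbolicity to positivity of the canonical bundle, and are not used here.

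The closest general result is due to Demailly: every entire curve in a manifold of general type satisfies an algebraic differential equation \cite{Dem11}. He proposed to iterate this theorem on the resulting directed varieties, under a stronger positivity hypothesis \cite{Dem15}. Global jet differentials on $X$ do not suffice, since their base locus can project onto $X$ \cite{DR15}. Passing to a foliation and studying the degree of its conormal bundle is McQuillan's strategy for surfaces.

Our first step is to consider the field $K$ generated by the coordinates of an entire curve and all their derivatives. Nevanlinna theory assigns degrees to finite-dimensional spaces of differentials of $K$. This point of view belongs to the theories of adelic curves and globally valued fields \cite{CM20,BDHS24}. Differentiation does not lower slopes. Thus a positive subspace either generates a finite-dimensional differential module, which defines a foliation, or contributes positive degree in every order of differentiation.

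Two estimates exclude the second alternative. The total degree in each high order is nonpositive. We derive this from the nonsingular case of Demailly's theorem, by choosing a section with a typical leading monomial, in the spirit of \cite{FW94,LM09}. Moreover, negative slopes can be made arbitrarily small. Here we adapt the algebraicity arguments of Bost and Bogomolov--McQuillan \cite{Bost01,BM16} and apply the theorem of Campana--P\u aun \cite{CP19}.

The second step treats curves tangent to a fixed foliation. Conormal degree $\tau$ forces the holonomy to expand by a factor exponential in $\tau$. On the other hand, the relevant pieces of leaves can be approximated by algebraic sets of subexponential degree. Auxiliary polynomials on leaves are a standard tool in transcendence theory; see, for example, \cite{Bin22}. A quantitative Sard argument of Yomdin's type \cite{YC04} shows that the two properties are compatible only near a set of real codimension two. No resolution of the singularities of the foliation is needed.

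Section~\ref{sec:tools} collects the tools, and Section~\ref{sec:degrees} introduces the degrees. The upper bound is proved in Section~\ref{sec:jets}. The foliation is constructed in Section~\ref{sec:foliation}. Section~\ref{sec:leaves} contains the metric estimate and completes the proof of Theorem~\ref{thm:main}.

\section{Analytic and algebraic tools}\label{sec:tools}

\subsection{Characteristic functions on perforated disks}
Normalize $dd^c$ by $dd^c\log|z|=\delta_0$. For a bounded domain $\Omega\ni0$, let $G_\Omega(a,\cdot)\geq0$ be its Green function, extended by zero. Let $m_\Omega$ be harmonic measure at $0$. For an entire curve $F$ in a projective manifold and a Hermitian line bundle $L$, put
\[
T_\Omega(F,L;a)=\int_\Omega G_\Omega(a,\cdot)\,F^*c_1(L),\qquad T_\Omega(F,L)=T_\Omega(F,L;0).
\]
A change of metric alters these numbers by $O(1)$, uniformly in $\Omega$.

Let $\sigma$ be a section of $L$ with $\|\sigma\|\leq1$ and $\sigma\circ F\not\equiv0$. Then $\log\|\sigma\circ F\|-T_\Omega(F,L;\cdot)$ is subharmonic and nonpositive. Averaging on the unit circle gives $T_\Omega(F,L)\geq-O(1)$, uniformly for $\Omega\supset\Delta_2$. If $\sigma\circ F$ has no zero, then
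\begin{equation}\label{eq:jensen}
T_\Omega(F,L)=-\int\log\|\sigma\circ F\|\,dm_\Omega+O(1).
\end{equation}

On a round disk, the area of a curve may be concentrated in extremely small bubbles, where the potential $T_\Omega(F,L;\cdot)$ is very large. The next lemma removes these bubbles and preserves the lemma on the logarithmic derivative. We write $\omega$ for the Fubini--Study form and $|F'|$ for the corresponding speed.

\begin{lemma}\label{lem:domains}
Let $F:\C\to\PP^m$ have infinite area, and let $0<\eta<1$. There are smoothly bounded domains $\Delta_{1/\eta}\subset\Omega\subset\Omega'\Subset\C$ such that $T=T_\Omega(F,\OO(1))\geq1/\eta$,
\[
\int\log(1+|z|+|F'|)\,dm_\Omega\leq\eta T,
\]
and on $\Omega$ one has $G_{\Omega'}(0,\cdot)\geq e^{-\eta T}$ and $T_{\Omega'}(F,\OO(1);\cdot)\leq e^{\eta T}$.
\end{lemma}

\begin{proof}
Put $\theta=\eta/30$. Choose $b\geq3$ with $\sum_{j\geq1}(1-\theta)^{j(b-1)}\leq\theta/40$. Choose $R_0\geq1/\eta$ with $\int_{\Delta_{R_0}}F^*\omega\geq4/\theta$. Let $R$ be large in terms of these choices.

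\step{Step 1: reduce a lifting.}
Consider pairs $(r,g)$, where $g:\Delta_r\to\C^{m+1}$ is holomorphic and $|g|\leq1$. The \emph{size} of the pair is $\tau=-\log|g(0)|$. A \emph{reduction} is a pair $(r(1-1/\tau),g^*)$ of size $(1-\theta)\tau$ such that $|g\wedge g^*|\leq e^{-\tau^b}$. A pair with these properties and smaller size also gives a reduction, after multiplication by a constant.

Start with a lifting $g_0$ of $F$ on $\Delta_R$, of size at least $\theta^{-1}\log R$. Perform reductions while they exist and the size is at least $\theta^{-1}\log R$. We obtain $g_0,\dots,g_l$, of sizes $\tau_0,\dots,\tau_l$. Write $(r,g)$ for the last pair, and put
\[
\tau=\tau_l,\qquad r'=r(1-1/\tau),\qquad q=2\tau^b.
\]
Since $\sum1/\tau_i\leq1/(\theta\tau)$, we have $r'\geq R/2$. On $\Delta_{r'}$, the Cauchy estimates give $|g_i'|\leq\tau$ and $|(g_i\wedge g_{i+1})'|\leq\tau e^{-\tau_i^b}$. The function
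\[
u=-10\sum_{i<l}\tau_i^{-b}\log\bigl(|g_i|\,|g_{i+1}|\bigr)
\]
is nonnegative and superharmonic. The choice of $b$ gives $qu(0)\leq\theta\tau$.

Where $u<1$, both $|g_i|$ and $|g_{i+1}|$ exceed $e^{-\tau_i^b/10}$. Use the affine chart of the largest coordinate of $g_i$. In this chart, $[g_i]-[g_{i+1}]$ consists of components of $g_i\wedge g_{i+1}$ divided by the product of the two denominators. It follows that the speeds of $[g_i]$ and $[g_{i+1}]$ differ by at most $e^{-\tau_i^b/2}$. Hence
\begin{equation}\label{eq:speeds}
\bigl|\,|F'|-|[g]'|\,\bigr|\leq e^{-3q}\qquad\text{on }\Delta_{r'}\cap\{u<1\}.
\end{equation}
The mean of $u$ on $\Delta_{R_0}$ is at most $u(0)$, which tends to zero as $R\to\infty$. Thus $[g]$ has area at least $2/\theta$ on $\Delta_{R_0}$. Jensen's formula gives $\tau\geq\theta^{-1}\log R$. The process therefore stopped because $(r,g)$ has no reduction.

\step{Step 2: use the absence of reductions.}
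The mean of $\log|g|$ on $|z|=r'$ is at least $-\theta\tau$. Otherwise, division by an outer function would give a reduction.

Put $S=\overline\Delta_{r'}\cap\{|g|\leq e^{-q}\}$. We construct a superharmonic function $u_0\geq0$ with $u_0\geq1$ on $S$ and $qu_0(0)\leq8\theta\tau$. We may assume $S\neq\varnothing$. Set $B_0=1$ and $h_0=g$. Inductively, let $z_i\in S$ maximize $|B_i|$, let $\beta_i$ be the Blaschke factor of $\Delta_r$ vanishing at $z_i$, and put
\[
c_i=h_i(z_i),\qquad h_{i+1}=(h_i-c_i)/\beta_i,\qquad B_{i+1}=\beta_iB_i.
\]
Then $g=\sum_{j<i}c_jB_j+B_ih_i$. By the choice of $z_i$,
\[
|c_i|\max_S|B_i|\leq\max_S|B_ih_i|\leq2^ie^{-q}.
\]
Stop at the first $i$ for which $|B_i(0)|\leq e^{-2\theta\tau}$ or $\max_S|B_i|\leq e^{-q/4}$. Since $|\beta_j(0)|\leq1-1/\tau$, we have $i\leq\tau^2$. Hence $\sum_{j<i}|c_j|\leq e^{-q/2}$ and $|h_i|\leq2$. In the first case, $h_i/2$ would give a reduction. So only the second case occurs, and we take $u_0=-(4/q)\log|B_i|$.

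\step{Step 3: choose the domains.}
Let $\Omega''$ be the component of $0$ in $\Delta_{r'}\cap\{u<1\}\cap\{|g|>e^{-q}\}$. Let $P\leq0$ be the Poisson integral of $\log|g|$ on $\Delta_{r'}$. On $\partial\Omega''$ we have $\log|g|\geq P-q(u+u_0)$. The least harmonic majorant of $\log|g|$ on $\Omega''$ satisfies the same inequality. Evaluation at $0$ gives
\[
\int G_{\Omega''}(0,\cdot)\,[g]^*\omega\geq(1-10\theta)\tau.
\]
Let $\Omega'\supset\Delta_{2R_0}$ be a large member of a smooth exhaustion of $\Omega''\cup\Delta_{3R_0}$. Put $\Omega=\{G_{\Omega'}(0,\cdot)>c\}$, where $c\in[\tau^{-2}/2,\tau^{-2}]$ is a regular value. The mass of $dd^c\log|g|$ on $\Delta_{r'}$ is at most $\tau^2$. Therefore
\[
\int_{\Omega''}G_\Omega(0,\cdot)\,[g]^*\omega\geq(1-11\theta)\tau.
\]
By \eqref{eq:speeds}, $T\geq\tau/2$. By Jensen's formula, $-\int\log|g|\,dm_\Omega\leq11\theta\tau$. On $\Omega'$ we have $|F'|\leq\tau/|g|+O(1)$ and $\log|z|\leq\theta\tau$. The integral in the statement is thus at most $13\theta\tau\leq\eta T$.

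Finally, $F^*\omega$ has mass at most $2\tau^2$ and density at most $e^{3q}$ on $\Omega'$. Its Green potential is $O(\tau^2(q+\log R))$, which is polynomial in $\tau$. The remaining assertions follow for large $R$.
\end{proof}

\subsection{Jet differentials, slopes, and fibrations}
Let $Z$ be a projective manifold of dimension $N$. Let $J_\ell Z\to Z$ be the bundle of $\ell$-jets of germs $(\C,0)\to Z$. The Green--Griffiths bundle $E_{\ell,m}$ consists of the polynomial functions of weight $m$ on its fibers. As $m\to\infty$, its rank is asymptotic to $m^{\ell N-1}/((\ell N-1)!\,\ell!^N)$.

\begin{theorem}[Demailly]\label{thm:demailly}
Let $A$ be an ample divisor and let $\epsilon>0$ be rational. Put
\[
\nu=\frac m{\ell N}\Bigl(1+\frac12+\dots+\frac1\ell\Bigr).
\]
There is $c>0$ such that, for every large $\ell$ and all sufficiently large and divisible $m$,
\[
h^0\bigl(Z,E_{\ell,m}\otimes\OO(\nu(\epsilon A-K_Z))\bigr)\geq c\,\nu^N\rk E_{\ell,m}.
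\]
\end{theorem}

This is the lower bound for $h^0$ in \cite[\S2]{Dem11}, with $V=T_Z$ and twisting $\mathbb Q$-line bundle $\epsilon A-K_Z$. The form in the Morse integral can then be taken positive.

A class $\alpha\in N_1(Z)_\R$ is \emph{movable} if it is nonnegative on effective divisors. It defines maximal and minimal slopes of torsion-free sheaves.

\begin{theorem}\label{thm:quoted}
The following statements hold.
\begin{enumerate}
\item The maximal slope of a tensor product of vector bundles, with respect to a movable class, is the sum of the maximal slopes \cite[\S4]{GKP16}.
\item If the tangent sheaf of a foliation has positive minimal slope with respect to a movable class, then its general leaves are algebraic with rationally connected closures \cite[Theorem~1.1]{CP19}.
\item Over an algebraically closed field of characteristic zero, a fibration of projective varieties is birationally equivalent to a toroidal morphism of smooth projective varieties with simple normal crossing boundaries \cite[Theorem~2.1]{AK00}.
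\end{enumerate}
\end{theorem}

\subsection{Semialgebraic estimates}
A semialgebraic set has \emph{complexity at most $P$}, where $P\geq2$, if it is a Boolean combination of sign conditions on at most $P$ polynomials of degree at most $P$. The complexity of a map is that of its graph. In our applications the number of variables is bounded. Cylindrical decomposition then shows that quantifier elimination and semialgebraic choice replace $P$ by $P^C$, where $C$ depends only on the number of variables \cite[Chapter~11]{BPR06}.

\begin{lemma}\label{lem:semialg}
Let $0<\delta,\gamma\leq1$.
\begin{enumerate}
\item Let $g$ be a real function of complexity at most $P$ on a cube of side $\delta$. Outside a subset of relative measure $\gamma$, its partial derivatives exist and have modulus at most $P^C|g|/(\gamma\delta)$.
\item Let $B$ have complexity at most $P$ and lie in a fixed bounded subset of $\R^l$. If $B$ contains no cube of side $\delta$, then it is covered by $P^C\delta^{1-l}$ balls of radius $\delta$.
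\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Fubini's theorem we may assume that there is one variable. Up to finitely many points, the set $\{|g'|>L|g|\}$ is a union of at most $P^C$ intervals on which $g$ is nonzero and $C^1$. On such an interval $J$, the function $\log|g|$ is monotone with speed greater than $L$.

There is a nontrivial equation $\sum q_i(x)g^i=0$ of degree at most $P^C$. By the Remez inequality, on at least half of $J$ every nonzero $q_i$ satisfies $\log|q_i|\geq\log\max_J|q_i|-P^C$. At each point, the two largest terms of the equation have moduli within a factor $P^C$ of each other. On that half of $J$, the values of $\log|g|$ therefore lie in $P^C$ intervals of length $P^C$. Thus $L|J|\leq P^C$, which proves (i).

(ii) A grid cube of side $\delta$ which meets $B$ also meets its boundary. The boundary lies in the zero set of a nonzero polynomial of degree at most $P^2$. Apply the covering estimate for real algebraic sets \cite[Chapter~5]{YC04}.
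\end{proof}

\section{Degrees along an entire curve}\label{sec:degrees}

\subsection{Models and admissible domains}
In Sections~\ref{sec:degrees}--\ref{sec:foliation}, $X$ is of general type and $H$ is very ample. Fix a countable algebraically closed field $k\subset\C$ over which both are defined. Let $f$ be an entire curve contained in no proper $k$-subvariety of $X$. Since $X$ is not uniruled, every rational curve lies in such a subvariety. Hence $f$ has infinite area.

Pullback by $f$ embeds $k(X)$ in the field of meromorphic functions on $\C$. Put
\[
D=d/dz,\qquad K_0=k(X)(z),\qquad K_{j+1}=K_j(DK_j),\qquad K=\bigcup_jK_j.
\]
A \emph{model} is a smooth projective $k$-variety $Z$ whose function field is a subfield of $K$. There are countably many models, and they form a directed system. Each carries a tautological holomorphic map $F_Z:\C\to Z(\C)$, whose image lies in no proper $k$-subvariety.

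For $a\in K$, put $a^\#=|Da|/(1+|a|^2)$. Take a model on which $a$ and $[1:a^2:Da]$ are morphisms. Let $B_a$ be the effective divisor with Weil function
\[
\log\max\{1,|a|^2,|Da|\}-\log\max\{1,|a|^2\}.
\]
The curve $F_Z$ meets neither $B_a$ nor the polar divisor $(z)_\infty$. Moreover, $(Da)_\infty\leq2(a)_\infty+B_a$.

Fix generators of $k(X)$, and let $S_j$ be the set of their derivatives of order at most $j$. On a model of $K_j$, the sum of the polar divisors of $z$ and the elements of $S_j$ is big. Thus \eqref{eq:jensen} gives, for every model $Z$ with $k(Z)\subset K_j$, every ample $A$, and all $\Omega\supset\Delta_2$,
\begin{equation}\label{eq:growth}
T_\Omega(F_Z,A)\leq C\Bigl(1+T_\Omega(f,H)+\int\log\Bigl(1+|z|+\sum_{a\in S_j}a^\#\Bigr)dm_\Omega\Bigr).
\end{equation}

\begin{definition}
A sequence of smoothly bounded domains $\Omega_i\supset\Delta_2$ is \emph{admissible} if $\tau_i=T_{\Omega_i}(f,H)\to\infty$ and
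\[
\int\log(1+|z|+a^\#)\,dm_{\Omega_i}=o(\tau_i)\qquad(a\in K).
\]
\end{definition}

The classical lemma on the logarithmic derivative and a diagonal choice of radii give an admissible sequence of disks. For Theorem~\ref{thm:main} we need more.

\begin{lemma}\label{lem:admissible}
There are an admissible sequence $(\Omega_i)$ and smoothly bounded domains $\Omega_i'\supset\Omega_i$ such that, for every model $Z$ and every positive line bundle $A$ on it,
\[
G_{\Omega'_i}(0,\cdot)\geq e^{-o(\tau_i)},\qquad T_{\Omega_i'}(F_Z,A;\cdot)\leq e^{o(\tau_i)}\qquad\text{on }\Omega_i.
\]
\end{lemma}

\begin{proof}
Choose a cofinal tower of projectively embedded models $Z_i\to X$, with $k(Z_i)=K_i$, on which the elements of $S_i$ are morphisms. Apply Lemma~\ref{lem:domains} to $F_{Z_i}$ with a parameter $\eta_i$. If $\eta_i$ is small, the integral in \eqref{eq:growth} can be absorbed on the left. This gives $T\leq C_i\tau_i$, with $C_i$ independent of $\eta_i$. Every $a\in K$ is a morphism on $Z_i$ for large $i$, and every model is dominated by $Z_i$ for large $i$. It now suffices to let $\eta_i$ tend to zero fast enough.
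\end{proof}

Fix any admissible sequence and a nonprincipal ultrafilter on its index set. For a line bundle $L$ on a model $Z$, define
\[
\deg L=\lim T_{\Omega_i}(F_Z,L)/\tau_i,
\]
where the limit is taken along the ultrafilter. By \eqref{eq:growth} it is finite. The degree is additive, compatible with pullback, and nonnegative on effective divisors. It vanishes on numerically trivial bundles, since their powers remain ample after a fixed ample twist. It is therefore given by a movable class $\alpha_Z$.

A subsheaf defined over $\C$ specializes to a subsheaf over $k$ of the same rank and numerical class. Hence Theorem~\ref{thm:quoted}(i),(ii) may be applied with slopes computed over $k$. Finally,
\begin{equation}\label{eq:degrees}
\deg B_a=\deg(z)_\infty=0,\qquad\deg H=1,\qquad\deg K_X>0.
\end{equation}
The last inequality holds because $K_X$ is big.

\subsection{Bounded maps and slopes}
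A \emph{$K$-bundle} is a finite-dimensional $K$-vector space $E$ identified with the generic fiber, extended to $K$, of a vector bundle on a model. We identify a bundle with its pullbacks. A subspace of $E$ becomes a subbundle on a suitable model. Thus subspaces and quotients are $K$-bundles, and $\deg E=\deg\det E$ is additive. Let $\mu_{\max}(E)$ be the supremum of $\deg/\rk$ over nonzero subspaces. Let $\mu_{\min}(E)$ be the infimum over nonzero quotients.

A valuation ring $\oo\supset k$ of $K$ has a center on every model and defines a free $\oo$-module $E_\oo\subset E$. Let $\VV$ be the set of valuation rings satisfying
\[
k[z]\subset\oo,\qquad D\oo\subset\oo.
\]
A linear map $E\to E'$ is \emph{bounded} if it sends $E_\oo$ into $E'_\oo$ for every $\oo\in\VV$.

\begin{lemma}\label{lem:bounded}
Let $L$ be a $K$-bundle of rank one. If some nonzero $s\in L$ belongs to $L_\oo$ for every $\oo\in\VV$, then $\deg L\geq0$.
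\end{lemma}

\begin{proof}
Choose a model on which $s$ is a rational section with disjoint zero and polar divisors. Let $B$ be the polar divisor. No ring in $\VV$ is centered on $B$.

The valuation rings of $K/k$ centered on $B$ form a closed, hence compact, subset of $\{0,1\}^K$. Each of them satisfies $z\notin\oo$, or else $a\in\oo$ and $Da\notin\oo$ for some $a$. These conditions are open, so finitely many elements $a$ suffice. Every point of a model is the center of a valuation ring. On a higher model, the pullback of $B$ is therefore supported in $(z)_\infty$ and finitely many $B_a$. By \eqref{eq:degrees}, $\deg B=0$.
\end{proof}

\begin{lemma}\label{lem:slopes}
The following rules hold for $K$-bundles.
\begin{enumerate}
\item Bounded isomorphisms do not lower $\deg$, bounded injections do not lower $\mu_{\max}$, and bounded surjections do not lower $\mu_{\min}$. A nonzero bounded map $E\to E'$ forces $\mu_{\min}(E)\leq\mu_{\max}(E')$.
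\item For $E'\subset E$, one has $\mu_{\min}(E)\geq\min\{\mu_{\min}(E'),\mu_{\min}(E/E')\}$.
\item If $\mu_{\max}(E)>\lambda$, then $E$ has a nonzero subspace with $\mu_{\min}>\lambda$.
\item $\mu_{\max}(E\otimes E')\leq\mu_{\max}(E)+\mu_{\max}(E')$.
\end{enumerate}
The maximal and minimal slopes of a nonzero $K$-bundle are finite.
\end{lemma}

\begin{proof}
For (i), apply Lemma~\ref{lem:bounded} to determinants. Statement (ii) follows from (i) and additivity. For (iii), let $\lambda'>\lambda$ be the slope of a subspace, and take a nonzero subspace of least dimension with slope at least $\lambda'$.

For (iv), pass to a model on which a given subspace of $E\otimes E'$ is a subbundle, and apply Theorem~\ref{thm:quoted}(i). The $\alpha_Z$-degree of a subsheaf is at most the degree of the subspace which it spans, so (iv) follows. Finiteness holds because a vector bundle and its dual are globally generated after an ample twist.
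\end{proof}

\subsection{Differentials}
Put $\MM=\Omega^1_{K/k}$. It carries the Lie derivative and the contraction
\[
D(c\,da)=Dc\,da+c\,d(Da),\qquad\iota(c\,da)=c\,Da.
\]
A model $Z$ defines the $K$-bundle $\MM_Z=\Omega^1_Z\otimes K\subset\MM$. If $Z'$ dominates $Z$, the inclusion $\MM_Z\to\MM_{Z'}$ is bounded. Thus the degrees of subquotients can only increase with the model.

If $a:Z\to\PP^1$ is a morphism and $a\in\oo$, then $da\in\MM_{Z,\oo}$. Apply this to $Da$, where $a$ runs through generators of the coordinate rings of a finite affine cover of $Z$. We obtain a model $Z'$ such that
\begin{equation}\label{eq:Dbounded}
D\MM_{Z,\oo}\subset\MM_{Z',\oo}\qquad(\oo\in\VV).
\end{equation}
The contraction $\iota:\MM_Z\to K$ is bounded as well.

We say that a finite-dimensional subspace $E\subset\MM$ \emph{lies above $\lambda$} if $\mu_{\min}(E)>\lambda$ in $\MM_Z$ for some model $Z$, and hence for all higher models. The zero subspace is included. A sum of two such subspaces lies above $\lambda$. Let $\MM(\lambda)$ be their union, and put
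\[
Q_Z(\lambda)=\MM_Z/(\MM_Z\cap\MM(\lambda)).
\]

\begin{lemma}\label{lem:filtration}
The following statements hold.
\begin{enumerate}
\item If $E$ lies above $\lambda$, so does $E+DE$.
\item For every model, $\mu_{\max}(Q_Z(\lambda))\leq\lambda$.
\item If $\lambda\leq0$, then $d\MM(\lambda)\subset\MM(\lambda)\wedge\MM$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The map $D:E\to(E+DE)/E$ is $K$-linear and surjective. It is bounded by \eqref{eq:Dbounded}. Apply Lemma~\ref{lem:slopes}(i),(ii).

(ii) Put $E_0=\MM_Z\cap\MM(\lambda)$. If the assertion fails, there is $E_0\subsetneq E'\subset\MM_Z$ with $\mu_{\min}(E'/E_0)>\lambda$. Choose $E''\supset E_0$ lying above $\lambda$. The bounded surjection $E'/E_0\to(E'+E'')/E''$ shows that $E'+E''$ lies above $\lambda$. Hence $E'\subset E_0$, a contradiction.

(iii) Let $E\subset\MM_Z$ have $\mu_{\min}(E)>\lambda$. Choose a model $Z'$ on which $E$ is a subbundle of the pullback of $\Omega^1_Z$. Exterior differentiation induces a $K$-linear map $E\to\Lambda^2Q_{Z'}(\lambda)$. It is bounded, since local generators of $E$ are regular forms on $Z'$. The target has maximal slope at most $2\lambda\leq\lambda$, so the map vanishes.
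\end{proof}

Let $\MM^j$ be the $K$-span of $dK_j$, and put $\GG^j=\MM^j/\MM^{j-1}$ for $j\geq1$. We have $\MM^{j+1}=\MM^j+D\MM^j$. Thus $D$ induces $K$-linear surjections $\GG^j\to\GG^{j+1}$. Fix $j_0\geq1$ such that these maps are isomorphisms for $j\geq j_0$. Let $\rho\geq0$ be the common dimension.

\section{An upper bound from jet differentials}\label{sec:jets}

\subsection{The highest order of a model}
\begin{proposition}\label{prop:top}
Let $j\geq j_0$. Let $Z$ be a model of a finite extension of $K_j$, on which $z$ is a morphism. Then the quotient $\GG^j$ of $\MM_Z=\MM^j$ has degree at most zero.
\end{proposition}

\begin{proof}
Put $\mathcal N=\MM^{j-1}\cap\ker\iota$. This subspace is defined over $k(Z)$. The quotient $\MM^{j-1}/\mathcal N$ is spanned by $dz$, so its degree is nonnegative by Lemma~\ref{lem:bounded}. It suffices to prove
\begin{equation}\label{eq:conormal}
\deg\mathcal N\geq\deg K_Z.
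\end{equation}

\step{Step 1: order the monomials.}
Put $N=\dim Z$ and $q=N-\rho-1$. Let $v_1,\dots,v_\rho$ be a transcendence basis of $K_j/K_{j-1}$. Choose rational forms $\eta_1,\dots,\eta_q$ spanning $\mathcal N$, and set $\eta_{q+1}=dz$ and $\eta_{q+1+i}=dv_i$.

These forms define a complete flag. Let $\widetilde L_i$ be its graded $K$-bundles in $\MM_Z$. Outside a subset of codimension two, it also extends to a flag of subbundles of $\Omega^1_Z$. Let $L_i$ be the line bundles on $Z$ which extend the graded pieces of this flag.

For a jet $\gamma$, write $\gamma^*\eta_i=\sum_{s\geq1}y_{is}t^{s-1}dt$. The $y_{is}$ with $s\leq\ell$ are coordinates of weight $s$ on the generic fiber of $J_\ell Z$. Call $y_{is}$ \emph{normal} if $i\leq q$, and \emph{tangential} otherwise. Order the variables by $s$ first and then by $i$.

The \emph{leading monomial} of a polynomial is chosen in three stages. First minimize the total degree in the normal variables. Then maximize the normal part lexicographically. Finally, maximize the tangential part lexicographically.

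A triangular change of frame $\eta_i'=\sum_{i'\leq i}g_{ii'}\eta_{i'}$ gives
\begin{equation}\label{eq:change}
y'_{is}=\sum_{i'\leq i}g_{ii'}y_{i's}+\sum_{i'\leq i,\ s'<s}P_{ii'ss'}\,y_{i's'},
\end{equation}
where the $P$'s are polynomials in variables of weight less than $s$. The leading term on the right is $g_{ii}y_{is}$. Hence leading monomials do not depend on the frame adapted to the flag.

Suppose that a section of $E_{\ell,m}\otimes L$ has leading monomial $\prod y_{is}^{\nu_{is}}$, and put $\nu_i=\sum_s\nu_{is}$. Its leading coefficient is a section of
\begin{equation}\label{eq:leading}
L\otimes L_1^{\nu_1}\otimes\dots\otimes L_N^{\nu_N}.
\end{equation}
This section is regular outside codimension two, and hence everywhere.

\step{Step 2: find a section with a typical leading monomial.}
Fix an ample $A$ and a rational $\epsilon>0$. Let $\nu$ be as in Theorem~\ref{thm:demailly}, and put $L=\OO(\nu(\epsilon A-K_Z))$. Call a monomial of weight $m$ \emph{typical} if $|\nu_i-\nu|\leq\epsilon\nu$ for every $i$.

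As $m\to\infty$, the vectors $(s\nu_{is}/m)$ become uniformly distributed on the standard simplex in $\R^{\ell N}$. The coordinates on this simplex have mean $1/(\ell N)$, nonpositive covariances, and $L^p$ norms at most $C_p/(\ell N)$. In the limit, $\nu_i/\nu$ therefore has mean one and variance $O((\log\ell)^{-2})$. Its moment of order $2N$ is bounded independently of $\ell$.

Filter $H^0(Z,E_{\ell,m}\otimes L)$ by leading monomials. By \eqref{eq:leading}, each graded piece has dimension at most $C(\nu+\sum\nu_i)^N$. By the inequalities of Chebyshev and Cauchy--Schwarz, the monomials which are not typical contribute at most
\[
C_\epsilon(\log\ell)^{-1}\nu^N\rk E_{\ell,m}
\]
when $m$ is large. Theorem~\ref{thm:demailly} now gives $\ell$, $m$, and a nonzero section $\Phi$, defined over $k$, with typical leading monomial.

Let $y^\beta$ be the normal part of this monomial. Let $\Phi_\beta$ be the coefficient of $y^\beta$ in $\Phi$. It is a nonzero polynomial in the tangential variables.

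\step{Step 3: evaluate along the curve.}
For $\phi(t)=\phi_1t+\dots+\phi_\ell t^\ell\in k[t]$, the formula
\[
a\longmapsto\sum_{s=0}^{\ell}D^sa\,\frac{\phi(t)^s}{s!}\pmod{t^{\ell+1}}
\]
defines a $K$-point $\gamma$ of $J_\ell Z$. It is an $\oo$-point for every $\oo\in\VV$. All normal variables vanish at $\gamma$, because $\iota\eta_i=0$ for $i\leq q$.

The differentials of $D^sv_1,\dots,D^sv_\rho$ form a basis of $\GG^{j+s}$. Hence the elements $D^sv_i$ with $s\geq1$ are algebraically independent over $k(Z)$. If $\phi_1\neq0$, the same holds for the $y_{is}(\gamma)$ with $i>q+1$. Also $y_{q+1,s}(\gamma)=s\phi_s$. For general $\phi$ we therefore have $\Phi_\beta(\gamma)\neq0$.

Let $W$ be the cotangent space of the fiber of $J_\ell Z$ at $\gamma$. The lowest Taylor term of $\Phi$ at $\gamma$ lies in $L\otimes\operatorname{Sym}^{|\beta|}W$. Its lexicographically largest term is $\Phi_\beta(\gamma)(dy)^\beta$.

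Let $\oo\in\VV$. Since $\gamma$ is an $\oo$-point, this Taylor term is integral for the natural lattice $W_\oo$. Filter $W$ by the weight $s$. The assignment $dy_{is}\mapsto\eta_i$ identifies each graded piece with $\MM_Z$. This identification does not depend on the frame, and so it identifies the lattices. Thus the flag defined by the ordered $dy_{is}$ has graded lattices $\widetilde L_{i,\oo}$.

Choose an $\oo$-basis of $W_\oo$ adapted to this flag. A triangular change of basis preserves the largest monomial. Consequently $\Phi_\beta(\gamma)$ is a nonzero element of $L\otimes\bigotimes_{i\leq q}\widetilde L_i^{\nu_i}$ which is integral at every $\oo\in\VV$. Lemma~\ref{lem:bounded} gives
\[
\sum_{i\leq q}\nu_i\deg\widetilde L_i+\nu(\epsilon\deg A-\deg K_Z)\geq0.
\]
Divide by $\nu$ and let $\epsilon\to0$. This proves \eqref{eq:conormal}.
\end{proof}

\subsection{Arbitrary models}
Higher models can increase the degree of $\GG^j$. After sufficiently many differentiations, this increase is visible in the highest order of another model.

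\begin{proposition}\label{prop:upper}
Let $j\geq j_0$, and let $Z$ be any model with $k(Z)\supset K_j$. Then the subquotient $\GG^j$ of $\MM_Z$ has degree at most zero. Consequently $\deg(\MM^j/\MM^{j_0})\leq0$.
\end{proposition}

\begin{proof}
Pass to a model on which $\MM^j$ is a subbundle of the pullback of $\Omega^1_Z$. Cover it by finitely many affine open sets $U$, and choose finitely many generators of the subbundle on each. Every generator is a finite sum $\eta=\sum c\,da$ with $c,a\in\OO(U)$. Choose $m\geq j$ such that all these functions belong to $K_m$, and fix $i>2(m-j)$. Put
\[
h_\eta=\sum\ \sum_{t=0}^{m-j}\binom it D^tc\;D^{i-t}a.
\]
In the Leibniz formula for $D^i\eta$, the terms with $t>m-j$ belong to $\MM^{j+i-1}$. For $t\leq m-j$, we have $d(D^tc)\in\MM^{2m-j}\subset\MM^{j+i-1}$. Hence
\[
dh_\eta\equiv D^i\eta\pmod{\MM^{j+i-1}}.
\]
In particular $dh_\eta\in\MM^{j+i}$, so $h_\eta$ is algebraic over $K_{j+i}$.

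Let $Z'$ be a model of the extension of $K_{j+i}$ generated by the $h_\eta$, on which $z$ and all $h_\eta$ are morphisms. If $\oo\in\VV$ is centered in $U$, the corresponding $h_\eta$ belong to $\oo$. Thus $dh_\eta\in\MM_{Z',\oo}$. The isomorphism $D^i:\GG^j\to\GG^{j+i}$ is therefore bounded for the structures given by $Z$ and $Z'$. Apply Proposition~\ref{prop:top} to $Z'$.
\end{proof}

\section{Construction of the foliation}\label{sec:foliation}

\subsection{Negative slopes}
\begin{proposition}\label{prop:negative}
For every $\delta>0$, one has $\MM(-\delta)=\MM$.
\end{proposition}

\begin{proof}
The subspace $\MM(-\delta)$ is stable under $D$ and contains $dz$. It suffices to show that it contains $\MM_X$. Write $Q_Z=Q_Z(-\delta)$, and suppose that $w=\rk Q_X$ is positive. We will show that $X$ is uniruled.

Let $\mathcal D$ be the space of $k$-derivations of $K$ which annihilate $\MM(-\delta)$. It is closed under brackets by Lemma~\ref{lem:filtration}(iii). Let $K^{\mathcal D}$ be its field of constants.

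\step{Step 1: produce first integrals.}
Identify $H^0(X,mH)$ with a subspace of $k(X)$ by a rational trivialization of $H$. Let $W=K\otimes_kH^0(X,mH)$, with the trivial bundle structure and the connection $\nabla=d\otimes1$. For $s=\sum c_i\otimes s_i$ and a product $P$ of elements of $\mathcal D$, put $\langle s,P\rangle=\sum c_iP(s_i)$. Let $W^l$ consist of the $s$ which pair to zero with all products of fewer than $l$ factors. We have
\[
\partial\langle s,P\rangle=\langle\nabla_\partial s,P\rangle+\langle s,\partial P\rangle\qquad(\partial\in\mathcal D).
\]
For $l\geq1$, take a model $Z$ on which $W^l$ is a subbundle. The displayed identity shows that its second fundamental form induces a bounded injection
\[
W^l/W^{l+1}\longrightarrow(W^{l-1}/W^l)\otimes Q_Z.
\]
The quotient $W/W^1$ is $\OO(mH)$. Lemmas~\ref{lem:slopes} and~\ref{lem:filtration}(ii) give $\mu_{\max}(W^l/W^{l+1})\leq m-l\delta$.

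Put $W^\infty=\bigcap_lW^l$. A quotient of a trivial bundle has nonnegative degree, so
\[
\sum_l(m-l\delta)\rk(W^l/W^{l+1})\geq0.
\]
Thus the indices $l\leq2m/\delta$ account for at least half of the rank of $W/W^\infty$.

Consider a product of $l$ elements of $\mathcal D$ as an operator $k(X)\to K$. Modulo shorter products, it is symmetric and $K$-multilinear in its factors. It vanishes modulo shorter products if one factor annihilates $k(X)$. The restriction of $\mathcal D$ to $k(X)$ has dimension $w$. Hence $\rk(W/W^{l+1})\leq\binom{l+w}w$, and
\[
\rk(W/W^\infty)=O(m^w).
\]

The space $W^\infty$ is stable under every $\nabla_\partial$. Its reduced echelon basis therefore has coefficients in $K^{\mathcal D}$. Each basis vector is a linear relation over $K^{\mathcal D}$ among sections of $mH$. It follows that $K^{\mathcal D}k(X)$ has transcendence degree at most $w$ over $K^{\mathcal D}$.

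Choose a finitely generated extension $L'$ of $k$ in $K^{\mathcal D}$ such that $L=L'k(X)$ has transcendence degree at most $w$ over $L'$. We may assume that $L'$ is algebraically closed in $L$. We have $dL'\subset\MM(-\delta)$, while $\MM_X$ has image of rank $w$ modulo $\MM(-\delta)$. Therefore, for every model $Z$ of $L$,
\[
Q_Z=\Omega^1_{L/L'}\otimes K,\qquad\rk Q_Z=w,\qquad\mu_{\min}(Q_Z^*)\geq\delta.
\]

\step{Step 2: compare with the tangent sheaf of the fibration.}
Represent $L/L'$ by a toroidal morphism $(Z,B)\to(Z',B')$ as in Theorem~\ref{thm:quoted}(iii). Let $\mathcal T\subset T_Z$ be the saturated relative tangent sheaf. Let $\mathcal I$ be the ideal of zeros of $\det\mathcal T\to\Lambda^wT_Z$. Write $\deg\mathcal I$ for the degree of the effective divisor obtained by principalizing $\mathcal I$. Then
\[
\alpha_Z\cdot c_1(\mathcal T)=\deg Q_Z^*-\deg\mathcal I.
\]
The $\alpha_Z$-degree of a subsheaf of $\mathcal T$ is at most the degree of its span in $Q_Z^*$. Hence every nonzero torsion-free quotient of $\mathcal T$ has $\alpha_Z$-degree at least $\delta-\deg\mathcal I$.

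In local toric coordinates, $\mathcal T$ is generically spanned by constant combinations of the fields $x_i\partial/\partial x_i$. So $\mathcal I$ is generated by squarefree monomials in the local equations $x_1,\dots,x_l$ of $B$, with no common factor. It is trivial away from $B$, and along $B$ it contains
\[
\mathcal J=\Bigl(\prod_{j\neq i}x_j:\ 1\leq i\leq l\Bigr).
\]
Let $\beta:(Z_1,B_1)\to(Z,B)$ be the barycentric subdivision, with $B_1$ reduced. It principalizes $\mathcal J$. Along the divisor belonging to a stratum of codimension $l$, the orders of $\mathcal J$ and $B$ are $l-1$ and $l$. Thus $\mathcal J$ pulls back to the ideal of $\beta^*B-B_1$, and
\[
\deg\mathcal I\leq\deg B-\deg B_1.
\]
The morphism $Z_1\to Z'$ is again toroidal. The boundaries have nonnegative degree, so after finitely many subdivisions we reach a model with $\deg\mathcal I<\delta$.

On this model $\mathcal T$ has positive minimal slope. By Theorem~\ref{thm:quoted}(ii), the general fibers of $Z\to Z'$ are rationally connected. They have dimension $w>0$ and map birationally to their images in $X$, because $L=L'k(X)$. Hence $X$ is uniruled, a contradiction.
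\end{proof}

\subsection{The positive part has finite rank}
\begin{theorem}\label{thm:structure}
One has $\MM(0)\subset\MM^{j_0}$. Moreover, there are a model $\pi:Z\to X$, a foliation $\FF$ on $Z$, and a subbundle $E\subset\pi^*\Omega^1_X$, all defined over $k$, such that $F_Z$ is tangent to $\FF$, the bundle $E$ annihilates $d\pi(T\FF)$, and $\deg E>0$.
\end{theorem}

\begin{proof}
Suppose that $\eta\in\MM(0)\setminus\MM^{j_0}$. Then $\rho\geq1$, and the forms $\eta,D\eta,D^2\eta,\dots$ are independent modulo $\MM^{j_0}$. Choose $c>0$ and a subspace $P_0\ni\eta$ lying above $c$. Put $\delta=c/(2\rho)$. By Proposition~\ref{prop:negative}, there is $E_0\supset P_0+\MM^0$ lying above $-\delta$. Choose $m\geq j_0$ with $E_0\subset\MM^m$, and choose $C>0$ such that $\MM^0$ lies above $-C$.

For $i\geq j_0$, put $P_i=\sum_{t\leq i}D^tP_0$ and $E_i=\sum_{t\leq i}D^tE_0$. Then
\[
P_i\subset E_i\subset\MM^{m+i},\qquad\MM^i\subset E_i.
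\]
By Lemma~\ref{lem:filtration}(i), the three spaces in the first chain lie above $c$, $-\delta$, and $-C$, respectively. Filter $\MM^{m+i}/\MM^{j_0}$ by their images. The graded pieces are quotients of these spaces. The first has rank at least $i+1$, the second at most $\rho(m+i)$, and the third at most $\rho m$. On a sufficiently high model,
\[
\deg(\MM^{m+i}/\MM^{j_0})\geq c(i+1)-\delta\rho(m+i)-C\rho m.
\]
The right side is positive for large $i$. This contradicts Proposition~\ref{prop:upper}.

Thus $\MM(0)$ is finite-dimensional, and it is spanned by rational forms on some model $Z$ dominating $X$. By Lemma~\ref{lem:filtration}(iii), these forms define a foliation $\FF$. The bounded map $\iota$ has a target of degree zero, so it vanishes on $\MM(0)$. Hence $F_Z$ is tangent to $\FF$.

Finally, $\deg\MM_X=\deg K_X>0$. Lemma~\ref{lem:slopes}(iii) gives a nonzero $E\subset\MM_X$ with $\mu_{\min}(E)>0$. In particular $E\subset\MM(0)$. Replace $Z$ by a higher model on which $E$ is a subbundle of $\pi^*\Omega_X^1$.
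\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:foliation}]
Apply Theorem~\ref{thm:structure} to an admissible sequence of disks.
\end{proof}

\section{Algebraic approximation of leaves and the dimension estimate}\label{sec:leaves}

\subsection{The covering statement}
Let $\pi:Z\to X$ be a surjective morphism of projective manifolds, with $\dim X=n$. Let $\FF$ be a foliation on $Z$ of rank $r\geq1$ and codimension $q$. Let $E\subset\pi^*\Omega_X^1$ be a subbundle of rank $s\geq1$ which annihilates $d\pi(T\FF)$.

Choose an embedding $Z\subset\PP^m$ for which $U=Z\cap\C^m$ is dense and carries the following data. There are regular functions $t_1,\dots,t_r,w_1,\dots,w_q$ which are \'etale coordinates. There are regular vector fields $\partial_1,\dots,\partial_r$ which span $T\FF$ and satisfy $\partial_it_j=\delta_{ij}$. Such an embedding is given by a very ample divisor containing the locus where a generic choice of these data degenerates. It can be chosen over any algebraically closed field of definition of $Z$ and $\FF$.

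The $\partial_i$ commute, and we write $\varphi_h=\exp(\sum h_i\partial_i)$ for their local flow. The symbol $\partial_{w_l}$ denotes a coordinate vector field. Put $A=\OO(1)$, and let $\sigma$ be the equation of the hyperplane at infinity, so that $\|\sigma(y)\|=(1+|y|^2)^{-1/2}$.

Use Fubini--Study metrics on $X$ and $Z$, and the induced metric on $E$. For $v\in TZ$, let $\|v\|_E$ be the norm of its image in $E^*$. This seminorm vanishes on $T\FF$. We use the same notation on $\Lambda^sTZ$. We also regard $X$ and $Z$ as compact real algebraic submanifolds of Euclidean spaces. Constants $C$ depend only on these fixed data.

\begin{definition}\label{def:point}
Let $1\leq\tau\leq p$ be integers. A point $y\in U$ with $|y|\leq e^p$ is a \emph{$(\tau,p)$-point} if there are an entire curve $F$ tangent to $\FF$, smoothly bounded domains $\Omega\subset\Omega'$, and $a\in\Omega$ such that $F(a)=y$ and
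\[
T_\Omega(F,\det E;a)\geq\tau,
\]
while $G_{\Omega'}(a,\cdot)\geq1/p$ and $T_{\Omega'}(F,A;\cdot)\leq p$ on $\Omega$.
\end{definition}

\begin{proposition}\label{prop:cover}
There is $C$ with the following property. Let $p\geq C$, and suppose that $\delta=p^Ce^{-\tau/s}\leq1$. Let $\lambda$ be an orthogonal projection of the Euclidean space containing $X$ onto $\R^{2n-1}$. Then the image under $\lambda\circ\pi$ of the set of $(\tau,p)$-points is covered by $p^C\delta^{2-2n}$ balls of radius $\delta$.
\end{proposition}

In the proof, $p$ is large and we use the scales
\[
\Lambda=e^{p^3},\qquad\varrho=\Lambda^{-C_0},\qquad\epsilon=e^{-p^4},\qquad L=e^{\tau/s}/p.
\]
Here $C_0$ is a large fixed constant. We may assume $1\leq L\leq e^p$. Note that $\epsilon$ is smaller than every fixed power of $\Lambda^{-1}$. If $|y|\leq\Lambda$, the flow $\varphi_h(y)$ is defined for $\max|h_i|\leq\varrho$. It moves $y$ and the coordinates $w_l$ by at most $1/2$, and its derivative in $y$ is bounded by $\Lambda^C$.

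\subsection{Auxiliary equations}
Put $N=r+q$, $d=p^{6(N+r)+1}$, and $M=dp^6$. For each $l\leq q$, choose a nonzero polynomial of degree at most $d$,
\[
\Phi_l(y,y')=\Phi_l\bigl(t(y),w(y);\,t(y'),w_l(y')\bigr),
\]
such that
\begin{equation}\label{eq:siegel}
\partial^I\Phi_l(y,y')\big|_{y'=y}=0\qquad(y\in U,\ |I|<M).
\end{equation}
Here and below, $\partial^I$ and $\partial_{w_l}$ act on $y'$. Each of the $O(M^r)$ expressions in \eqref{eq:siegel} is a polynomial of degree $O(M)$ on $U$. Thus there are $O(M^{N+r})$ linear conditions on at least $d^{N+r+1}/C$ unknowns, and $\Phi_l$ exists.

A \emph{system} is a tuple $\Psi=(\Psi_1,\dots,\Psi_q)$ in which each $\Psi_l$ has the form
\[
\partial^I\partial_{w_l}^i\partial_y^\beta\Phi_l,\qquad|I|\leq M,\quad i,|\beta|\leq d.
\]
The derivative $\partial_y^\beta$ is taken in the coordinates $(t(y),w(y))$. There are at most $p^C$ systems, and their degrees are at most $p^C$.

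Call $(y,y')$ \emph{$\Psi$-regular} if $|y'|\leq\Lambda$ and, for every $l$,
\begin{equation}\label{eq:regular}
|\Psi_l|+\sum_i|\partial_i\Psi_l|\leq\epsilon|\partial_{w_l}\Psi_l|,\qquad\sum_{l'\neq l}|\partial_{w_{l'}}\Psi_l|<\tfrac12|\partial_{w_l}\Psi_l|.
\end{equation}
For such a pair and $u\in T_yZ$, there is a unique vector $v=v_\Psi(y,y';u)$ in the span of the $\partial_{w_l}$ at $y'$ with
\[
d_y\Psi(u)+d_{y'}\Psi(v)=0.
\]
It depends holomorphically on $y'$. It will serve as an algebraic substitute for the transport of $u$ by holonomy.

\begin{lemma}\label{lem:charts}
Let $y$, $F$, and $\Omega$ be as in Definition~\ref{def:point}. Let $y'\in F(\Omega)\cap U$ satisfy $|y'|\leq\Lambda/2$. There is a system $\Psi$ such that $(y,\varphi_h(y'))$ is $\Psi$-regular whenever $|h|\leq\varrho^4$.
\end{lemma}

\begin{proof}
Fix $l$. Choose $\beta$ of least length such that $\Phi=\partial_y^\beta\Phi_l(y,\cdot)$ is a nonzero polynomial in $(t,w_l)$. Differentiate \eqref{eq:siegel} and use the minimality of $\beta$. We find that $\Phi$ vanishes to order $M$ at $y$ along the leaf. Condition \eqref{eq:regular} is homogeneous, so we may scale $\Phi$ to have largest coefficient of modulus one. Put
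\[
c_{I,i}=\frac{\partial^I\partial_{w_l}^i\Phi(y')}{I!\,i!},\qquad b_i=\max_I|c_{I,i}|\varrho^{3|I|}.
\]
An application of $\partial_j$ raises the degree of a polynomial by at most $C$. It multiplies the sum of the moduli of its coefficients by at most $C$ times the degree. Hence $\partial^I\partial_{w_l}^i\Phi/(I!\,i!)$ is a section of $A^{C(d+|I|)}$ of norm at most $C^{d+|I|}$. For large $C_0$, this gives
\begin{equation}\label{eq:coeff}
|c_{I,i}|\varrho^{|I|}\leq\Lambda^{Cd}.
\end{equation}

If $|I|\leq M/2$, then $(\partial^I\Phi)\circ F$ vanishes to order at least $M/2$ at $a$. The maximum principle on $\Omega'$ gives, on $\Omega$,
\begin{align*}
\log\bigl\|(\partial^I\Phi/I!)\circ F\bigr\|
&\leq C(d+|I|)\bigl(1+T_{\Omega'}(F,A;\cdot)\bigr)-\tfrac M2G_{\Omega'}(a,\cdot)\\
&\leq Cp(d+|I|)-\frac M{2p}.
\end{align*}
Use \eqref{eq:coeff} for $|I|>M/2$. We obtain $b_0\leq\Lambda^{Cd}e^{-M/(2p)}\leq\epsilon^{3d}$.

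On the other hand,
\[
\Phi\bigl(t(y')+h,\ w_l(\varphi_hy')+\zeta\bigr)=\sum c_{I,i}h^I\zeta^i.
\]
The maximum of $|\Phi|$ on the polydisk of radius $\varrho^3/2$ about $(t(y'),w_l(y'))$ is at least $\Lambda^{-Cd}$. Thus $\max_ib_i\geq\Lambda^{-Cd}$. Choose $i\leq d$ maximizing $b_i\epsilon^{2i}$. Then
\[
i\geq1,\qquad b_{i-1}\leq\epsilon^2b_i,\qquad b_i\geq\epsilon^{3d}.
\]
Choose $I$ with $|c_{I,i}|\varrho^{3|I|}=b_i$. By \eqref{eq:coeff}, $|I|\leq Cdp\leq M$. Take $\Psi_l=\partial^I\partial_{w_l}^{i-1}\partial_y^\beta\Phi_l$. Up to a constant factor, $\Psi_l(y,\cdot)$ is
\[
\psi=\frac{\partial^I\partial_{w_l}^{i-1}\Phi}{I!\,(i-1)!}.
\]

Let $y''=\varphi_{h_0}(y')$, where $|h_0|\leq\varrho^4$. Re-expanding at $h_0$ changes $c_{J,j}$ by at most
\[
\bigl((1-\varrho)^{-|J|-r}-1\bigr)b_j\varrho^{-3|J|}\leq\tfrac1{10}b_j\varrho^{-3|J|}\qquad(|J|\leq M+1).
\]
Hence $|\psi|+\sum_j|\partial_j\psi|\leq CM\varrho^{-3}\epsilon^2|c_{I,i}|$ at $y''$.

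To compute the transverse derivatives, note that $t\circ\varphi_h=t+h$. Thus $\partial_{w_{l'}}\psi(y'')$ is $i$ times the coefficient of $h^I$ in
\[
\frac{\partial_{w_l}^i\Phi(\varphi_hy'')}{i!}\cdot\partial_{w_{l'}}(w_l\circ\varphi_h)(y'').
\]
The second factor has constant term $\delta_{ll'}$, and its coefficient of $h^J$ has modulus at most $\varrho^{-2|J|}$. Therefore $|\partial_{w_l}\psi(y'')|\geq i|c_{I,i}|/2$, whereas $|\partial_{w_{l'}}\psi(y'')|\leq C\varrho\,i|c_{I,i}|$ for $l'\neq l$. These estimates imply \eqref{eq:regular}.
\end{proof}

\subsection{The maximum principle and the Sard argument}
Call a vector $u\in T_yZ$ \emph{slow} if the following conditions hold for all systems $\Psi,\Psi'$ and all $y'$:
\begin{enumerate}[label=\textup{(S\arabic*)},leftmargin=3em]
\item $\|v_\Psi(y,y';u)\|_E\leq L$ if $(y,y')$ is $\Psi$-regular;
\item $\|v_\Psi(y,y';u)-v_{\Psi'}(y,y';u)\|_E\leq\epsilon^{1/2}$ if $(y,y')$ is regular for both systems;
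\item $\|v_\Psi(y,y;u)-u\|_E\leq\epsilon^{1/2}$ if $(y,y)$ is $\Psi$-regular.
\end{enumerate}
Call $y\in U$ \emph{rigid} if $\|u_1\wedge\dots\wedge u_s\|_E\leq p^{-1/2}$ for all slow vectors $u_1,\dots,u_s$ at $y$. These definitions use a bounded number of variables. The slow vectors and the rigid points therefore form semialgebraic sets of complexity at most $p^C$.

\begin{lemma}\label{lem:rigid}
Every $(\tau,p)$-point is rigid.
\end{lemma}

\begin{proof}
Use the notation of Definition~\ref{def:point}, and let $u_1,\dots,u_s$ be slow vectors at $y$. Where $(y,F(z))$ is $\Psi$-regular, put
\begin{align*}
J_\Psi(z)&=\|v_\Psi(y,F(z);u_1)\wedge\dots\wedge v_\Psi(y,F(z);u_s)\|_E,\\
\Theta_\Psi(z)&=\log J_\Psi(z)+T_\Omega(F,\det E;z)+\tfrac1p\bigl(\log\|\sigma(F(z))\|-2T_\Omega(F,A;z)\bigr).
\end{align*}
The function $J_\Psi$ is the norm of a holomorphic section of $F^*\det E^*$. On an open set where it is defined and not identically zero,
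\begin{equation}\label{eq:subharmonic}
dd^c\Theta_\Psi\geq p^{-1}F^*c_1(A).
\end{equation}
By (S1), $J_\Psi\leq L^s$. Hence $\Theta_\Psi\leq s\log L$ on $\partial\Omega$. Both potentials are $O(p)$ on $\Omega$.

Let $\Theta^*<\infty$ be the supremum of $\Theta_\Psi(z)$ over all systems and all $z\in\Omega$ where it is defined. Suppose that $\Theta^*>s\log L+1$. Choose $\Psi'$ and $z_0$ with $\Theta_{\Psi'}(z_0)\geq\Theta^*-\epsilon$. The preceding bounds imply
\[
J_{\Psi'}(z_0)\geq e^{-Cp},\qquad|F(z_0)|\leq e^{Cp^2}\leq\Lambda/2.
\]
Let $\Psi$ be the system given by Lemma~\ref{lem:charts} at $F(z_0)$. By (S1) and (S2), $|J_\Psi-J_{\Psi'}|\leq sL^{s-1}\epsilon^{1/2}$ at $z_0$. Thus $\Theta_\Psi(z_0)\geq\Theta^*-\epsilon^{1/4}$.

Put $h(z)=t(F(z))-t(F(z_0))$. Let $V$ be the component of $z_0$ in the set of $z\in\Omega\cap F^{-1}(U)$ with $|h(z)|<\varrho^4$. Since $F$ is tangent to $\FF$, we have $F(z)=\varphi_{h(z)}(F(z_0))$ on $\overline V$. Hence $\Theta_\Psi$ is defined on $\overline V$. By \eqref{eq:subharmonic}, the function $\Theta_\Psi-\Lambda^{-C}|h|^2$ is subharmonic on $V$. There is therefore $z_1\in\partial V$ with
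\[
\Theta_\Psi(z_1)\geq\Theta^*-\epsilon^{1/4}+\Lambda^{-C}|h(z_1)|^2.
\]
This excludes $z_1\in\partial\Omega$. So $|h(z_1)|=\varrho^4$, and $\Theta_\Psi(z_1)>\Theta^*$, a contradiction.

We have proved $\Theta^*\leq s\log L+1$. By Lemma~\ref{lem:charts}, $(y,y)$ is regular for some $\Psi$. Evaluation at $a$ gives $J_\Psi(a)\leq e^5L^se^{-\tau}=e^5p^{-s}$. Condition (S3) completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cover}]
Let $B\subset\R^{2n-1}$ be the image of the rigid points under $\lambda\circ\pi$. Put $\delta=p^{C_1}/L$, where $C_1$ is a large constant. By Lemmas~\ref{lem:rigid} and~\ref{lem:semialg}(ii), it suffices to show that $B$ contains no cube of side $\delta$.

Suppose that it contains such a cube $Q$. Choose a map $x\mapsto y(x)$ of complexity at most $p^C$ from $Q$ to the rigid points, with $\lambda\pi(y(x))=x$. It is differentiable almost everywhere.

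\step{Step 1: the partial derivatives are usually slow.}
Fix one coordinate of $Q$, and denote differentiation in it by a dot. Let $Q'$ be the set where $\dot y$ exists and is not slow. On $Q'$, choose witnesses $y'(x)$, $\Psi$, and possibly $\Psi'$ for the failure of one of (S1)--(S3). In the case of (S3), take $y'=y$. The choice can be made with complexity at most $p^C$, where $C$ does not depend on $C_1$. The chosen systems are locally constant almost everywhere.

Apply Lemma~\ref{lem:semialg}(i) to the coordinates of $y'(x)$ in the real embedding of $Z$. Apply it also to the real and imaginary parts of $\Psi_l(y(x),y'(x))$ and $\Psi'_l(y(x),y'(x))$. All functions are extended by zero outside $Q'$. If $C_1$ is large, then outside a set of measure $|Q|/(4n)$ we have
\[
\|\dot y'\|\leq L/p,\qquad|d_y\Psi_l(\dot y)+d_{y'}\Psi_l(\dot y')|\leq L|\Psi_l|,
\]
and likewise for $\Psi'$.

Write $\dot y'=\sum a_i\partial_i+v$, where $v$ lies in the span of the $\partial_{w_l}$. Then $|a_i|\leq\Lambda^C$. The first inequality of \eqref{eq:regular} gives
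\[
|d_y\Psi_l(\dot y)+d_{y'}\Psi_l(v)|\leq\Lambda^C\epsilon\,|\partial_{w_l}\Psi_l|.
\]
The second inequality of \eqref{eq:regular} then implies
\[
\|v_\Psi(y,y';\dot y)-\dot y'\|_E\leq\Lambda^C\epsilon\leq\tfrac12\epsilon^{1/2}.
\]
The same estimate holds for $\Psi'$. Thus the chosen witnesses violate none of (S1)--(S3). It follows that $|Q'|\leq|Q|/(4n)$.

\step{Step 2: contradict rigidity.}
By Step~1, there is $x\in Q$ at which all partial derivatives $u_1,\dots,u_{2n-1}$ of $y$ are slow. Their images $d\pi(u_i)$ are sent by $\lambda$ to the standard basis. They therefore span a real hyperplane in $T_{\pi(y(x))}X$. Every unit vector of this hyperplane is a combination of them with coefficients bounded by $C$.

A real hyperplane contains a unitary basis of the complex tangent space. The map $\pi^*TX\to E^*$ is an orthogonal projection. Hence some $s$ of the $u_i$ have exterior product of $E$-norm at least $1/C$. For large $p$, this contradicts the rigidity of $y(x)$.
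\end{proof}

\subsection{Completion of the proof}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $k$ as in Section~\ref{sec:degrees}. There are countably many proper $k$-subvarieties of $X$, so their union has dimension at most $2n-2$. There are also only countably many quadruples $(Z,\pi,\FF,E)$ over $k$. For each of them, fix the auxiliary data of this section over $k$.

Let $x\in\Ent(X)$ lie on no proper $k$-subvariety, and choose an entire curve $f$ with $f(0)=x$. Apply Theorem~\ref{thm:structure} to the admissible sequence of Lemma~\ref{lem:admissible}. We obtain a quadruple and a lifting $F=F_Z$, which meets $U$. Along a subsequence,
\[
T_{\Omega_i}(F,\det E)\geq2c\tau_i,\qquad T_{\Omega_i}(F,A)=O(\tau_i),
\]
for some $c>0$. It suffices to bound the dimension of the set $Y$ of points $x$ which lead to one fixed quadruple.

Fix a small $\eta>0$. Put $\tau=\lfloor c\tau_i\rfloor$, $p=\lceil e^{\eta\tau}\rceil$, and $a=e^{-2\tau}$. For a domain $\Omega\supset\Delta_2$, the difference $G_\Omega(a,z)-G_{\Delta_1}(a,z)$ is nonnegative and harmonic in $a\in\Delta_1$. Harnack's inequality gives
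\[
T_{\Omega_i}(F,\det E;a)=T_{\Omega_i}(F,\det E)+O(1+|a|\tau_i).
\]
It also bounds $G_{\Omega_i'}(a,\cdot)$ from below by a constant multiple of $\min\{1,G_{\Omega'_i}(0,\cdot)\}$. The affine coordinates of $F$ are meromorphic at $0$, so $|F(a)|\leq e^{O(\tau)}$. By Lemma~\ref{lem:admissible}, $F(a)$ is a $(\tau,p)$-point for large $i$ in the subsequence. The distance from $x$ to $\pi(F(a))$ is less than $e^{-\tau}$.

Let $Y_\tau$ be the open $e^{-\tau}$-neighborhood of the image in $X$ of the $(\tau,\lceil e^{\eta\tau}\rceil)$-points. We have shown that $Y$ lies in the Borel set $Y^*=\limsup_{\tau\to\infty}Y_\tau$. By Proposition~\ref{prop:cover}, every projection $\lambda(Y_\tau)$ is covered by $p^C\delta^{2-2n}$ balls of radius $C\delta$, where $\delta=p^Ce^{-\tau/s}$. For small $\eta$, the series $\sum_\tau p^C\delta^\gamma$ converges whenever $\gamma>C'\eta$, with $C'$ independent of $\eta$. Hence
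\[
\dim_H\lambda(Y^*)\leq2n-2+C'\eta
\]
for every orthogonal projection $\lambda$ onto $\R^{2n-1}$.

By the Marstrand--Mattila theorem \cite[Chapter~9]{Mat95}, almost every such projection of $Y^*$ has dimension $\min\{\dim_HY^*,2n-1\}$. If $C'\eta<1$, it follows that $\dim_HY\leq2n-2+C'\eta$. Letting $\eta\to0$ proves the theorem.
\end{proof}

\section*{AI Use Disclosure}
This paper, including its proofs, was written by an AI system. It has not been checked by a human referee.

\end{document}
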